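\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathscr T}
\newcommand{\M}{\mathscr M}
\newcommand{\Dir}{\mathcal D}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\flip}{\mathfrak{flip}}
\newcommand{\sU}{\mathsf U}
\newcommand{\sD}{\mathsf D}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{conj}[lem]{Conjecture}

\title{\bf Entropy decay and typical mixing for the flip walk\\ on triangulations of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the edge flip walk on triangulations of the sphere with $n$ vertices, started from any triangulation outside a set of vanishing proportion, is close to uniform in total variation after $n^{9/4}(\log n)^{O(1)}$ steps. The proof is a logarithmic Sobolev inequality with a small defect. It avoids the factor $n$ that is lost when mixing is deduced from a spectral gap.
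\end{abstract}

\section{Introduction}

Edge flips have been used to simulate random surfaces since the 1980s \cite{KKM85}, and it is natural to ask how many flips produce a fresh sample. Budzinski \cite{Bud17} proved that at least $cn^{5/4}$ are needed on a triangulation with $n$ vertices. He observed that this remains true from a typical starting point, and he conjectured that polynomially many flips suffice. We give an upper bound with a small exponent for typical starting points.

Let $\T_n$ be the set of rooted triangulations of the sphere with $n$ vertices, loops and multiple edges being allowed, and let $\pi$ be the uniform measure on $\T_n$. If the edge $e$ of $T$ borders two distinct triangles, $\flip(T,e)$ is the triangulation in which $e$ is replaced by the other diagonal of the quadrilateral they form. Otherwise $\flip(T,e)=T$. When the root edge is flipped, its new orientation is given by a fair coin. One step of the \emph{flip walk} flips a uniform edge. Its transition matrix $P$ is symmetric.

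\begin{thm}\label{main}
There is a constant $C$ such that for all $n\geq C$, all $R\geq C\log n$ and all $k\geq R^C n^{9/4}$,
\[\pi\left(\left\{T\in\T_n:\ \|P^k(T,\cdot)-\pi\|_{TV}>e^{-R}\right\}\right)\leq e^{-R}.\]
\end{thm}

Thus $n^{9/4}(\log n)^{O(1)}$ flips suffice for all but a polynomially small fraction of the starting points, and $n^{9/4+\varepsilon}$ flips suffice for all but a fraction $\exp(-n^{\varepsilon/C})$. If $R$ is a large multiple of $n$, the exceptional set is empty. The conjecture of \cite{Bud17} is therefore a by-product, but with a large exponent. We do not determine the true order of the mixing time, either from a typical or from the worst starting point.

The closest earlier result concerns quadrangulations. Caraceni and Stauffer \cite{CS20} obtained the bound $O(n^{13/2})$ by using flips to simulate leaf moves on Schaeffer's labelled trees, and we borrow from them the idea of a comparison with a chain on trees. See \cite{Car20} for edge rotations, and \cite{CS23} for growth schemes designed to treat other classes of maps. The bounds of \cite{CS20,Car20} come from the spectral gap, so they pay a factor $\log(1/\min\pi)$, of order $n$. For triangulations of a convex polygon, Alev, Frishberg, Sarantis and Tetali \cite{AFST26} removed this factor with a logarithmic Sobolev inequality and reached $n^2(\log n)^{O(1)}$. They rely on cutting a polygon into independent polygons along a central triangle, which has no direct analogue on the sphere.

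Our proof uses the mobiles of Bouttier, Di Francesco and Guitter \cite{BDG04}. The line-breaking code of Foata and Fuchs \cite{FF70,AB21} bounds the entropy of a function of a mobile by the effect of moves that prune a subtree and graft it elsewhere. Large subtrees are only moved at a small rate. We realize each move by letting the subtree descend a geodesic, one level at a time. Descending one level amounts to shearing the map along two geodesics, by a variant of the slit-slide-sew operation of Bettinelli \cite{Bet14}. The main geometric point is that a partly sheared map remembers where it was sheared, which controls the congestion. All the costs are small on typical mobiles, and the other mobiles only create a defect in the inequality. This defect is harmless for most starting points.

\section{Combinatorial preliminaries and surgeries}

We fix a large $n$ and $R\geq C_0\log n$, with $C_0$ a large constant. The letter $C$ denotes absolute constants, and \emph{$A\lesssim B$ means $A\leq R^CB$}. In particular $\log n\lesssim1$. The ratio $\#\T_{N+1}/\#\T_N$ is bounded above and below, see \cite[Section 2]{Bud17}. For a function $g$ on $\T_N$ we set
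\[\Dir(g)=\E\Big[\sum_e\big(g(\flip(T,e))-g(T)\big)^2\Big],\]
where $T$ is uniform in $\T_N$. In this section triangulations are unrooted. We identify a \emph{flip} $\varphi$ with a triangulation rooted at the flipped edge. If $g$ does not depend on the root and $\nabla_\varphi g$ is its increment, then
\begin{equation}\label{flipsum}
\sum_\varphi(\nabla_\varphi g)^2=\frac{\#\T_N}{3N-6}\,\Dir(g).
\end{equation}

A \emph{cap} is a triangle two of whose sides are glued together. If $a$ is an oriented edge of $T$, let $T\oplus a$ be obtained by doubling $a$, drawing a loop at its origin between the two copies, and filling this loop with a cap. We call the two new triangles a \emph{bud}. One flip moves a bud to the next edge around its vertex. Two flips move it to the other end of its edge: flip the loop, then the former inner edge of the cap.

More generally, detach a half-edge of the cubic dual of $T$ from its vertex and erase the resulting vertex of degree $2$. This gives a map $M$ with a free end. A \emph{slide} attaches the free end again, on a side of an edge of $M$ that belongs to the same face as the side where it used to be. Attaching it to its own edge is allowed and creates a cap. If $M$ is connected, every reattachment that yields a sphere is a slide.

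\begin{lem}\label{slide}
If the degrees in $T$ are at most $\Delta$, a slide from $T$ to $T'$ is a sequence of at most $2\Delta$ flips. Each of these flips determines $T$, $T'$ and the sliding half-edge up to $O(\Delta^2)$ possibilities.
\end{lem}

\begin{proof}
The face of $M$ has length at most $2\Delta$. To move the point of attachment past a vertex of this face, flip the edge that joins them. The sliding half-edge is adjacent to the flipped edge, and detaching it gives back $M$.
\end{proof}

We call $T^+$ an \emph{extension} of $T$ if it is some $T\oplus a$, or if its dual is obtained by drawing a new edge across a face of the dual of $T$, between two new vertices. In the second case $T^+$ is one slide away from some $T\oplus a$.

\paragraph{Mobiles.}
For us, a \emph{mobile} is a rooted plane tree with the following decorations. Each node has a colour in $\{1,2\}$. Its children are split into two ordered lists, the \emph{flat} children and the \emph{linked} children. Each linked child has an additional \emph{link colour} in $\{1,2\}$. We write $\M_m$ for the set of mobiles with $m$ nodes, and $|v|$ for the number of nodes in the subtree of $v$.

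If the root of $\tau$ has flat subtrees $E_1,\dots,E_b$ and linked subtrees $F_1,\dots,F_l$, we define a word by
\[
w(\tau)=\begin{cases}w(E_1)\cdots w(E_b)\,L_1\cdots L_l\,\sD\,\sU&\text{(colour 1)},\\ w(E_1)\cdots w(E_b)\,\sU\,L_1\cdots L_l\,\sD&\text{(colour 2)},\end{cases}
\qquad
L_i=\begin{cases}\sD\,w(F_i)\,\sU&\text{(link colour 1)},\\ \sD\,\sU\,w(F_i)&\text{(link colour 2)}.\end{cases}
\]
The letters $\sU$ and $\sD$ are steps $+1$ and $-1$ of a height function.

This word is the contour of a tree-like figure made of triangles, minus one side called the \emph{base}. The figure is built recursively. Each displayed pair $\sD,\sU$ forms two sides of a triangle whose third side is called flat. We glue the base of $F_i$ to the flat side of the triangle of $L_i$. We hang these $l$ triangles in order, each by the origin of its side $\sD$, at the origin of the side $\sD$ of the triangle of the root. The flat side of the latter is the provisional base. Then, for $i=b,\dots,1$, we glue a triangle with three flat sides to the base of $E_i$ and to the provisional base, and its third side becomes the provisional base. The last one is the base of $\tau$.

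Finally, we glue to the base of $\tau$ a cap, whose two other sides add $\sU\sD$ to the word. We read the word cyclically and glue each $\sU$ to the $\sD$ that matches it. Let $\Phi(\tau)$ be the result.

A \emph{position} is a gap between two letters. A \emph{run} is a maximal set of positions of equal height that are not separated by lower positions. The gluing identifies the positions of each run. The run of minimal height gives a vertex $x$. Any other run $\rho$ is preceded by a letter $\sU$ and followed by the matching $\sD$, which form an edge $e(\rho)$. Its last position is the point where the triangles of some node hang, or the tip of the cap. We write $\rho^+$ for the run containing the position after this $\sD$.

The following is the bijection of \cite[Section 4.2]{BDG04} for triangulations, with the successor rule written as a matching of parentheses. Its inverse cuts the edges whose ends are at different distances from $x$, keeping each triangle attached at the origin of its side $\sD$.

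\begin{lem}[Bouttier, Di Francesco, Guitter]\label{bdg}
The map $\Phi(\tau)$ is a triangulation of the sphere, and distances to $x$ are heights above the minimum. Together with its last cap and the vertex $x$, it determines $\tau$. Removing the bud that contains this cap, and rooting at its place, gives a bijection from $\M_m$ to the pairs $(T,x)$ with $T\in\T_{m+1}$ and $x$ a vertex of $T$.
\end{lem}

In a triangulation with a marked vertex $x$, consider a path $v_0,\dots,v_j$ along which the distance to $x$ decreases. We call it \emph{tight} if, for $0<i<j$, no edge on its left side at $v_i$ leads closer to $x$.

The edges $e(\rho),e(\rho^+),e(\rho^{++}),\dots$ form the \emph{chain} of $\rho$. We orient the sphere so that their letters $\sU$ are on the left. \emph{Chains are tight.} Indeed, the left side between $e(\rho)$ and $e(\rho^+)$ consists of the positions of $\rho^+$ that precede $\rho$. All of them are followed by a $\sU$, so nothing hangs there, and we only meet flat edges and edges going up.

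A \emph{site} $s$ of a mobile $t$ is a place where a child can be inserted: a node called its \emph{owner}, a rank in one of its two lists, and a link colour if needed. Let $t\oplus_sE$ be $t$ with the mobile $E$ grafted at $s$. The new letters are inserted at a position of the word of $t$, the \emph{position of $s$}. The \emph{run of $s$} is the run $\rho$ of this position, except for link colour $1$, where it is $\rho^+$.

\begin{lem}\label{samerun}
If $s$ and $s'$ have the same run, then $\Phi(t\oplus_sE)$ and $\Phi(t\oplus_{s'}E)$ differ by a slide of the base of $E$.
\end{lem}

\begin{proof}
Detach the base of $E$ from the triangle created by the grafting. The remaining letters are matched as in the word of $t$ with $w(E)$ inserted in the run of $s$. For link colour $1$, this holds because erasing the two letters around $w(E)$ has the same effect as moving $w(E)$ after the next $\sD$. This matching only depends on the run, so both sites give the same map $M$.

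If a letter of $E$ is matched with a letter of $t$, then one end of the base comes from a node of $E$ and the other from a node of $t$. So the base is not a loop, and $M$ is connected. Otherwise $\Phi(t)$ is a component of $M$, and in both maps the base is a loop at the vertex of the run.
\end{proof}

\paragraph{Shears.}
Let $\gamma=(e_1,\dots,e_j)$ be a tight path of $T$, with vertices $v_0,\dots,v_j$. Cut along $\gamma$, and let $\ell_i,r_i$ be the left and right copies of $e_i$. Glue $\ell_{i+1}$ to $r_i$ for $i<j$, and glue caps to $\ell_1$ and $r_j$. We obtain a triangulation $Z(T,\gamma)$ of the sphere with one more vertex than $T$. The cap on $\ell_1$ is its \emph{top cap}.

\begin{lem}\label{shear}
Assume that the degrees in $T$ are at most $\Delta$.
\begin{enumerate}
\item If $j=1$, then $Z(T,\gamma)$ is one slide away from $T\oplus e_1$. If $j\geq2$, it is two slides away from $Z(T,(e_2,\dots,e_j))$.
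\item The map $Z(T,\gamma)$, its top cap and $x$ determine $d_T(v_1,x)$. Together with $d_T(v_j,x)$, they determine $(T,\gamma)$ up to $O(\Delta^2)$ possibilities.
\end{enumerate}
\end{lem}

\begin{proof}
The map $T\oplus e_1$ has a triangle glued to $\ell_1$, to $r_1$ and to a cap. Detaching $\ell_1$ and capping it gives $Z(T,(e_1))$. For $j\geq2$, fill the slit with a triangle glued to $r_1,\ell_1,\ell_2$, glue $\ell_{i+1}$ to $r_i$ for $2\leq i<j$, and cap $r_j$. Detaching and capping $\ell_1$ gives $Z(T,\gamma)$. Doing so with $\ell_2$ instead gives $Z(T,(e_2,\dots,e_j))$. All these maps are connected, so the operations are slides.

For the second item, let $d_i=d_T(v_i,x)$. In $Z=Z(T,\gamma)$, the left copy of $v_i$ is merged with the right copy of $v_{i-1}$ into a vertex $w_i$. Here we count $v_0$ as a right copy and $v_j$ as a left copy. The glued edges form a path $w_1,\dots,w_j$, the \emph{seam}.

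Consider a path of $Z$ that leaves the seam at $w_i$ with $i<j$, avoids the caps, and is stopped when it meets the seam again or reaches $x$. It is a path of $T$. After its first step it is at $T$-distance at least $d_i$ from $x$: either it starts from $v_{i-1}$, or it starts on the left at $v_i$ and tightness applies. So its length is
\begin{itemize}
\item at least $d_i-d_k$ if it ends at $w_k$ on the right;
\item at least $d_i-d_k+1$ if it ends at $w_k$ on the left;
\item at least $d_i+1$ if it ends at $x\neq w_j$.
\end{itemize}
A path that leaves the seam for good at $w_j$ needs at least $d_j$ steps to reach $x$. It follows that $d_Z(w_i,x)=d_i$ for all $i$. It also follows that every geodesic from $w_1$ to $x$ visits $w_j$, and that none of them rejoins the seam from the left.

The top cap gives $w_1$, hence $d_1$. Then $w_j$ is the only vertex at distance $d_j$ from $x$ on a geodesic from $w_1$ to $x$. There are $O(\Delta^2)$ choices for the second cap and for the last edge of the seam. The rest of the seam is found backwards: at $w_k$, turn from the outgoing edge through the left side, and take the first edge that ends a geodesic from $w_1$ to $w_k$. Once the seam and the caps are known, the shear can be undone.
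\end{proof}

Let $\rho$ be a non-minimal run of $t$, other than the tip of the cap. Its last position is that of two linked sites $s_1(\rho)$ and $s_2(\rho)$, with link colours $1$ and $2$. Their runs are $\rho^+$ and $\rho$. Moving $E$ from $s_2(\rho)$ to $s_1(\rho)$ lowers it by one level, and we call this a \emph{step}. The next lemma realizes a step with two shears. Write $T_i=\Phi(t\oplus_{s_i(\rho)}E)$, and let $\delta,\upsilon$ be the letters $\sD,\sU$ of the linking triangle of $E$.

\begin{lem}\label{step}
Let $H\geq1$ be an integer such that the heights in $w(E)$ stay at least $-H$. For $i=1,2$ there is an initial segment $\gamma_i$ of the chain of $T_i$ starting with the edge of $\upsilon$, with the following properties. It has at most $2H+1$ edges, it ends at a distance from $x$ that is a multiple of $H$, and $Z(T_1,\gamma_1)$ and $Z(T_2,\gamma_2)$ differ by one slide.
\end{lem}

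\begin{proof}
Let $-h$ be the minimal height in $w(E)$. For $1\leq i\leq h$, let $a_i$ be the first $\sD$ of $w(E)$ that reaches $-i$, and $a'_i$ the last $\sU$ that leaves $-i$. Let $(b'_i,b_i)_{1\leq i\leq q}$ be the letters $(\sU,\sD)$ of the chain of $\rho$ in $t$. In both $T_1$ and $T_2$, the letter $b'_1$ is glued to $\delta$. We now rename $b'_1:=\upsilon$. Writing $\sim$ for a gluing, the two maps are given by
\begin{align*}
T_2:&\quad b'_i\sim a_i,\quad a'_i\sim b_i&&(i\leq\min(q,h)),\\
T_1:&\quad b'_1\sim b_1,\quad b'_{i+1}\sim a_i,\quad a'_i\sim b_{i+1}&&(i\leq\min(q-1,h)).
\end{align*}
The remaining $a_i,b_i$ are glued to $a'_i,b'_i$ respectively, and all the other gluings are the same in both maps.

Suppose $h<q$. Let $j$ be the smallest integer in $(h,q]$ such that $H$ divides $q-j$, and take $j$ edges of each chain. In both sheared maps, $\upsilon$ and $b_j$ are capped, and
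\[b'_{i+1}\sim a_i,\ \ a'_i\sim b_i\ \ (i\leq h),\qquad b'_{i+1}\sim b_i\ \ (h<i<j),\qquad b'_i\sim b_i\ \ (i>j).\]
Suppose $h\geq q$. Take the whole chains, which have $h$ edges in $T_2$ and $h+1$ in $T_1$. In both sheared maps, $\upsilon$ and $a_h$ are capped, and
\[a'_i\sim b_i\ \ (i\leq q),\qquad b'_{i+1}\sim a_i\ \ (i<q),\qquad a'_{i+1}\sim a_i\ \ (q\leq i<h).\]
In each case the two maps only differ by the cyclic order of the sides of the linking triangle. So the base of $E$ is attached on one side or on the other of the dual edge leading to the top cap. This edge is a bridge, so its two sides are in the same face.
\end{proof}

We finish with estimates on typical mobiles. We call a mobile $\tau$ \emph{good} if the following hold.
\begin{itemize}
\item Each node has at most $R^2$ children, and each vertex of $\Phi(\tau)$ has degree at most $R^2$.
\item The subtree of each node $v$ has height at most $R|v|^{1/2}$ and at least $|v|/R^3$ leaves, and the heights in its word are at most $R^2|v|^{1/4}$ in absolute value.
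\end{itemize}
We call a triangulation good if its degrees are at most $R^2$ and its diameter is at most $R^3n^{1/4}$.

\begin{lem}\label{good}
Uniform mobiles and triangulations whose size is between $n/2$ and $n$ are good with probability at least $1-n^Ce^{-5R}$. In a good mobile with $m$ nodes, for all $k\geq1$,
\begin{equation}\label{sizes}
\sum_v\min(1,|v|/k)\lesssim m/\sqrt k.
\end{equation}
\end{lem}

\begin{proof}
The underlying tree is a conditioned Galton--Watson tree whose offspring law is proportional to $(2^{a+1}-1)y^a$. We can choose $y<1/2$ so that this law is critical, and it has exponential tails. The conditioning has polynomial probability. Given its size, each subtree is again a uniform mobile. The bounds on the numbers of children and of leaves follow from standard large deviations.

By \cite{ADJ13}, such a tree of size $k$ has height at least $z\sqrt k$ with probability at most $Ce^{-cz^2}$. Given the lists, the colours are independent and uniform. So the heights of the successive bases along a branch have independent centred increments in $\{-1,0,1\}$, and Hoeffding's inequality bounds the heights in the words.

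By \cite[Proposition 30]{CLG19}, the root degree of a critical Boltzmann triangulation of the $1$-gon has an exponential tail. Conditioning on the size and summing over the rootings costs a polynomial factor. The statement on triangulations then follows from Lemma~\ref{bdg}.

Finally, the nodes with $j\leq|v|<2j$ form at most $m/j$ descending paths, each of length $\lesssim\sqrt j$. Summing over dyadic $j$ gives \eqref{sizes}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

The theorem will follow from a logarithmic Sobolev inequality with a defect. We write $\Ent(u)=\E[u\log u]-\E[u]\log\E[u]$.

\begin{prop}\label{lsi}
There is a set $B\subset\T_n$ with $\pi(B)\leq e^{-4R}$ such that, for every $f:\T_n\to\mathbb R$,
\[\Ent(f^2)\leq R^Cn^{5/4}\,\Dir(f)+e^R\,\E[f^2\mathbf 1_B].\]
\end{prop}

We fix $f$. Let $g_0$ be the square root of the mean of $f^2$ over all rootings. The shears need a spare vertex, so we also consider smaller triangulations. If $g$ is a function on $\T_N$ that does not depend on the root, let $g'(T)$ be the mean of $g(T\oplus a)$ over the oriented edges $a$ of $T\in\T_{N-1}$. We set
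\[g_1=g_0',\quad g_2=g_1',\quad m=n-3,\quad G=g_1\circ\Phi\ \text{ on }\M_m,\quad G^-=g_2\circ\Phi\ \text{ on }\M_{m-1}.\]
By Lemma~\ref{bdg}, $\#\M_m$ is of order $n\,\#\T_n$. Moreover, the image of a uniform mobile under $\Phi$, seen as an unrooted map, has a bounded density with respect to a uniform triangulation of the same size.

A quantity is \emph{negligible} if it is at most $n^C\E[f^2\mathbf 1_B]$ for a set $B$ that does not depend on $f$, with $\pi(B)\leq n^Ce^{-5R}$. We write $X\preccurlyeq Y$ if $X\lesssim Y$ up to a negligible term.

The square of each function above, at any point, is bounded by a sum of $f^2$ over $n^{O(1)}$ triangulations, each of which is involved at $n^{O(1)}$ points. We will compare values of these functions along sequences of moves. Each sequence is determined by any one of the mobiles it visits, or by the triangulation it decorates, together with $O(\log n)$ bits. Using $(a-b)^2\leq2a^2+2b^2$ at its two ends and Lemma~\ref{good}, we see that the sequences involving an object that is not good give a negligible contribution. \emph{We therefore assume below that all these objects are good.}

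Let $\|\cdot\|_\psi$ be the Orlicz norm for $\psi(u)=u^2\log(1+u^2)$, and let $\|g\|_*=\inf_c\|g-c\|_\psi$. By \cite[Proposition 4.1]{BG99}, $\|g\|_*^2$ and $\sup_c\Ent((g+c)^2)$ are comparable up to absolute constants. Two further facts follow from the definition. Passing to a measure with bounded density increases $\|\cdot\|_\psi$ by at most a constant factor. If all atoms have mass at least $e^{-Cn}$, then $\|X\|_\psi^2\lesssim n\,\E[X^2]$.

\begin{lem}\label{bud}
Let $g\in\{g_0,g_1\}$, and let $\osc_g(T)$ be the maximum of $|g(T^+)-g'(T)|$ over the extensions $T^+$ of $T$. Then
\[\Dir(g')\lesssim\Dir(g),\qquad\E[\osc_g^2]\preccurlyeq n^{1/4}\Dir(g),\qquad\|g\|_*^2\preccurlyeq\|g'\|_*^2+n^{5/4}\Dir(g).\]
\end{lem}

\begin{proof}
A flip of $e$ in $T$ is also a flip in $T\oplus a$, unless the bud is on $e$. In that case we move the bud away, flip, and move it back, using $O(1)$ flips. Jensen's inequality and \eqref{flipsum} give the first bound.

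Any two extensions of $T$ are joined by $\lesssim n^{1/4}$ flips: slide to a bud, move the bud along a geodesic, and slide again. Hence $\osc_g(T)^2\lesssim n^{1/4}\sum(\nabla_\varphi g)^2$, where the sum runs over all flips of these kinds on $T$. Each flip determines $T$ up to its root and $\lesssim1$ choices, so \eqref{flipsum} gives the second bound.

For the third, let $T$ be uniform and choose a uniform vertex of degree at most $11$. At least half of the vertices qualify. Take a non-loop edge at this vertex, and slide an end of its dual around the vertex until it forms a cap. After at most $11$ flips we obtain a map $T^-\oplus a$. Each pair $(T^-,a)$ has $O(1)$ preimages, so the law of $T^-$ has bounded density and
\[\E\big[(g(T)-g'(T^-))^2\big]\lesssim\Dir(g)+\E[\osc_g^2].\]
We conclude with the triangle inequality for $\|\cdot\|_\psi$ and the two facts above.
\end{proof}

We now estimate the cost of moving subtrees. In the next lemma $t$ and $E$ are mobiles whose sizes add up to $m$. If $s$ is a site of $t$ with owner $v$, we set
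\[\omega(t,E,s)=\min(1,|v|/|E|)+|E|^{-1/2},\]
where $|v|$ is computed in $t$.

\begin{lem}\label{route}
There is a function $G_*(t,E)$ such that
\begin{equation}\label{long}
\frac1{\#\M_m}\sum_{t,E,s}\omega(t,E,s)\big(G(t\oplus_sE)-G_*(t,E)\big)^2\preccurlyeq n^{5/4}\Dir(g_0).
\end{equation}
Moreover, if $s,s'$ range over the pairs of sites owned by a same leaf of $t$, then
\begin{equation}\label{short}
\frac1{\#\M_m}\sum_{t,E,s,s'}\big(G(t\oplus_sE)-G(t\oplus_{s'}E)\big)^2\preccurlyeq n^{5/4}\Dir(g_0).
\end{equation}
\end{lem}

\begin{proof}
Let $\Phi^+(t\oplus_sE)$ be $\Phi(t\oplus_sE)$ with a bud on the base of $E$. It has $n$ vertices. Each mobile is of the form $t\oplus_sE$ in at most $m$ ways. By Lemma~\ref{bud}, replacing $G$ by $g_0\circ\Phi^+$ in both sums therefore costs $\preccurlyeq n^{5/4}\Dir(g_0)$. We fix for each $t$ a site $s_*$ whose run is minimal, and set $G_*(t,E)=g_0(\Phi^+(t\oplus_{s_*}E))$. Since $\log n\lesssim1$, we may restrict the sums to $k\leq|E|<2k$ for some $k$. Lemma~\ref{step} then applies with a fixed $H\lesssim k^{1/4}$.

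Let $\rho$ be the run of $s$. The \emph{route} of $(t,E,s)$ slides $E$ to $s_2(\rho)$, makes a step to $s_1(\rho)$, slides to $s_2(\rho^+)$, makes a step, and so on. When the minimal run is reached, it slides to $s_*$. The slides are those of Lemma~\ref{samerun}, and the bud stays on the base during them.

A step is performed as follows, in the notation of Lemma~\ref{step}. We move the bud along $\gamma_2$ to its last edge. Using the first item of Lemma~\ref{shear}, we shear along this edge, and then along longer and longer final segments of $\gamma_2$, until we reach $Z(T_2,\gamma_2)$. We slide to $Z(T_1,\gamma_1)$, and perform the same operations backwards along $\gamma_1$. A step takes $\lesssim H$ flips, so a route takes $\lesssim n^{1/4}H$ flips.

We next bound the total weight of the routes that use a given flip $\varphi$. We claim that $\varphi$ determines the following up to $\lesssim n^2$ possibilities:
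\begin{itemize}
\item a mobile $\tau$ visited by the route;
\item either its subtree $E$, or an edge $z$ among the first $2H+1$ edges of the chain that starts at the linking triangle of $E$.
\end{itemize}
Indeed, there are at most $n^2$ choices for $x$ and for the last cap of $\Phi(\tau)$. If $\varphi$ moves the bud, or belongs to a slide of Lemma~\ref{samerun}, we recover $\Phi(\tau)$ by Lemma~\ref{slide} and by removing the bud. Otherwise Lemma~\ref{slide} gives a sheared map together with its top cap. The distance from the lower end of the sheared path to $x$ is a multiple of $H$, and it is within $2H+1$ of $d_T(v_1,x)$. So it can take at most three values, and the second item of Lemma~\ref{shear} proves the claim.

Fix $\tau$ and $z$. The sites of $t$ can be seen as sites of $\tau$, where the subtrees of their owners are at least as large. Suppose that the route from $s$ makes a step at $\rho$. Then the position of $s$ lies between the two letters of $e(\rho)$. So in $\tau$, the letter $\delta$ of $E$ is the first $\sD$ after this position that goes below the height of $\rho$. This height is within $2H+2$ of that of $z$. Hence \emph{each site is compatible with only $O(H)$ subtrees $E$}. A node owns $\lesssim1$ sites, so by \eqref{sizes} the total weight of the routes is
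\[\lesssim H\sum_v\big(\min(1,|v|/k)+k^{-1/2}\big)\lesssim Hm/\sqrt k.\]
When $E$ is known instead of $z$, the same bound holds without the factor $H$. By Cauchy--Schwarz and \eqref{flipsum}, the contribution of the routes to \eqref{long} is
\[\lesssim\frac{n^{1/4}H\cdot n^2\cdot Hm/\sqrt k}{\#\M_m}\sum_\varphi(\nabla_\varphi g_0)^2\lesssim n^{5/4}\,\frac{H^2}{\sqrt k}\,\Dir(g_0)\lesssim n^{5/4}\Dir(g_0).\]

A leaf owns three sites. The two linked ones are related by one step, and the flat one has the same run as one of them. So each term of \eqref{short} needs $\lesssim H$ flips. By \eqref{sizes}, a mobile has $\lesssim m/\sqrt k$ subtrees of size at least $k$. The same computation then gives the bound $Hmk^{-1/2}\Dir(g_0)\lesssim n\Dir(g_0)$.
\end{proof}

It remains to show that these moves control the entropy. An \emph{arrangement} $\sigma$ places \emph{slots} $1,\dots,m-1$ in the $2m$ ordered lists, flat and linked, of nodes $1,\dots,m$. It also gives a link colour to each slot placed in a linked list. Let $\sigma^i$ be $\sigma$ with slot $i$ deleted, and let $a(\sigma)$ be the largest number of slots at a node.

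\begin{lem}\label{urn}
If $\sigma$ is a uniform arrangement, then for all functions $F$ and $F^-$,
\[\Ent(F^2)\lesssim\sum_{i=1}^{m-1}\E\big[a(\sigma)^C\big(F(\sigma)-F^-(\sigma^i)\big)^2\big].\]
\end{lem}

\begin{proof}
Let $\xi_i\in\{\text{flat},\text{linked}\}$ be the type of slot $i$, and let $\bar F=\E[F^2|\xi]^{1/2}$. Then $\Ent(F^2)=\Ent(\bar F^2)+\E[\Ent(F^2|\xi)]$.

Given the other types, of which $b$ are flat, slot $i$ is flat with probability $(m+b)/(5m-4-b)$. This lies in $[1/5,1/2]$ and changes by at most $1/(2m)$ when $b$ changes by one. So Dobrushin's influence matrix has norm at most $1/2$. Under this condition, with conditional probabilities bounded below, the entropy is at most a constant times the sum of the single-coordinate conditional entropies \cite{Mar19}. Hence
\[\Ent(\bar F^2)\leq C\sum_i\E\big[(\bar F(\xi)-\bar F(\xi^{(i)}))^2\big],\]
where $\xi^{(i)}$ is $\xi$ with $\xi_i$ changed. The law of $\sigma^i$ given $\xi$ does not depend on $\xi_i$. By the triangle inequality in $L^2$, the $i$-th term is therefore at most $C\,\E[(F(\sigma)-F^-(\sigma^i))^2]$.

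Given $\xi$, we can build $\sigma$ by inserting the slots in increasing order, each at the head of a list or just after an earlier slot of its type. These choices and the link colours are independent and uniform, and each choice has between $m$ and $2m$ values. The logarithmic Sobolev inequality for product measures \cite{DS96} bounds $\E[\Ent(F^2|\xi)]$ by $C\log m$ times the sum of the mean squared changes of $F$ when one choice or colour is resampled.

Resampling a colour leaves $\sigma^i$ unchanged. Resampling the choice of $i$ moves a block of consecutive slots, formed by $i$ and the larger slots that directly follow it. We move these slots one at a time. If slot $j$ is moved between $\sigma$ and $\tilde\sigma$, then $\sigma^j=\tilde\sigma^j$, and we compare both values of $F$ with $F^-(\sigma^j)$. In such an intermediate $\sigma$, the block consists of two segments of lists, one of which contains $j$. So it has at most $2a(\sigma)$ slots, and there are $O(m\,a(\sigma)^C)$ possibilities for the original arrangement and the new choice. Each new choice has probability at most $1/m$, which concludes the proof.
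\end{proof}

\begin{lem}\label{mobilelsi}
We have $\|G\|_*^2\preccurlyeq n^{5/4}\Dir(g_0)$.
\end{lem}

\begin{proof}
A \emph{shape} is a mobile whose node colours are forgotten. We use the code of Foata and Fuchs \cite{FF70,AB21}. A slot is \emph{first} if it is the smallest slot of its node, and nodes without slots are leaves. The root is the node of slot $1$. The child in slot $i$ is the node of slot $i+1$ if that slot is first. Otherwise, or if $i$ is the last slot, it is the smallest leaf not used yet.

This is a bijection from arrangements to shapes with labelled nodes. Its inverse numbers the edges along the paths from the root to the successive leaves. So a uniform arrangement with independent uniform node colours gives a uniform mobile $\tau$, with a uniform order on its leaves.

The same rule applied to $\sigma^i$ gives a shape with $m-1$ nodes. Let $v$ be the node of slot $i$ and let $E$ be the subtree in this slot. The new shape is obtained as follows.
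\begin{enumerate}
\item[(a)] If $i$ is not first, let $\lambda$ be the leaf just before the earliest leaf of $E$. Then $E$ is removed from $v$ and takes the place of $\lambda$.
\item[(b)] If $i$ is first and $v$ has other children, let $\lambda$ be the leaf just before the earliest leaf of their subtrees. These subtrees are transferred to $\lambda$, with the same lists, order and link colours. Then $E$ takes the place of $v$.
\item[(c)] If $i$ is the only slot of $v$, then $E$ takes the place of $v$.
\end{enumerate}
Let $\tau_i\in\M_{m-1}$ be the result when the surviving nodes keep their colours. Set
\[Q=\sum_i\E\big[(G(\tau)-G^-(\tau_i))^2\big]+\E\Big[\sum_{\text{leaves }\lambda}\big(G(\tau)-G^-(\tau\setminus\lambda)\big)^2\Big].\]

We first show that $\Ent((G+c)^2)\preccurlyeq Q$, uniformly in $c$. Given the shape, the node colours are independent bits. The mobile $\tau_i$ does not depend on the colour of $v$ when $i$ is first, and $\tau\setminus\lambda$ does not depend on that of $\lambda$. So the mean conditional entropy given the shape is at most $CQ$. For the entropy of the shape, we apply Lemma~\ref{urn} to the root mean squares $F$ and $F^-$ of $G+c$ and $G^-+c$ over the node colours. The colours of $\tau_i$ are uniform, so
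\[(F(\sigma)-F^-(\sigma^i))^2\leq\E\big[(G(\tau)-G^-(\tau_i))^2\,\big|\,\sigma\big].\]
Since $a(\sigma)\lesssim1$ for good mobiles, the claim follows.

We now bound $Q$ by decomposing the passage from $\tau$ to $\tau_i$ into $\lesssim1$ operations. In case (a), we \emph{transfer} $E$ to the flat site of $\lambda$. In case (b), we transfer the other subtrees to $\lambda$ one by one, from left to right. In cases (b) and (c), we then \emph{convert} the only child of $v$ into a flat child. In all cases, we finally \emph{delete} a node whose only child is flat, and this child takes its place.

Let $\mathcal S$ be the set of subtrees of $v$ that are transferred. Suppose that they have $l$ leaves in total and that $\tau$ has $\Lambda\gtrsim m$ leaves. Given $\tau$, a given leaf $\lambda$ comes just before the earliest of these $l$ leaves with probability $1/\Lambda$. In addition, some other leaf below $v$ must come before all of them. If $\lambda$ is not below $v$, each such leaf does so with conditional probability $1/(l+1)$.

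Now consider one transfer $t\oplus_sE'\to t\oplus_{s'}E'$ with $|E'|=k$, where $v$ owns $s$ and $\lambda$ owns $s'$. We have $l\gtrsim k$. The transfer determines $\tau$ and $\mathcal S$ up to $\lesssim1$ possibilities, because the subtrees transferred before are the children of $\lambda$. So, in units of $1/\#\M_m$, its total weight in $Q$ is
\[\lesssim\frac1m\Big(\min(1,|v|/k)+\mathbf 1_{\lambda\text{ is below }v}\Big),\]
with sizes computed in $t$. The sum of these weights over $s'$ is
\[\lesssim\min(1,|v|/k)+|v|/m\lesssim\omega(t,E',s).\]
By \eqref{sizes} and the bound on the height, their sum over $s$ is
\[\lesssim k^{-1/2}+m^{-1/2}\lesssim\omega(t,E',s').\]
Comparing both ends of the transfer with $G_*(t,E')$ and using \eqref{long}, we see that the transfers contribute $\preccurlyeq n^{5/4}\Dir(g_0)$.

A given conversion or deletion has total weight $\lesssim1$. Indeed, it determines the whole sequence up to $\lesssim m$ choices for the other node involved, if there is one, and each choice has probability $\lesssim1/m$. The conversions are therefore bounded by \eqref{short}.

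In a deletion, as in the removal of a leaf, two triangles glued along a flat side disappear. The map before the operation is an extension of the map after it. Each mobile of $\M_{m-1}$ arises from $O(m)$ such operations. By Lemma~\ref{bud}, they contribute $\lesssim m\,\E[\osc_{g_1}^2]\preccurlyeq n^{5/4}\Dir(g_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lsi}]
We split the entropy according to the unrooted map:
\[\Ent(f^2)=\Ent(g_0^2)+\E\big[\Ent(f^2\,|\,\text{unrooted map})\big].\]
A map has at most $6n$ rootings, so the conditional entropy is at most $C\log n$ times the conditional variance \cite{DS96}. Two rootings of a good map are joined by $\lesssim n^{1/4}$ of the root moves of Lemma~\ref{app}. The conditional variance is thus $\lesssim n^{1/4}$ times the sum of the squared increments of $f$ over all root moves in that map. By Lemma~\ref{app}, the mean of this sum is at most $Cn\Dir(f)$. So the last term is $\preccurlyeq n^{5/4}\Dir(f)$.

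The triangle inequality gives $\Dir(g_0)\leq\Dir(f)$, and Lemma~\ref{bud} gives
\[\Ent(g_0^2)\preccurlyeq\|g_2\|_*^2+n^{5/4}\Dir(f).\]
By Lemma~\ref{bdg}, a uniform mobile $\tau\in\M_m$ satisfies $\Phi(\tau)=T\oplus a$, where $T$ is uniform in $\T_{n-2}$ and $a$ is its root. Hence $\|g_2\|_*^2\lesssim\|G\|_*^2+n\,\E[\osc_{g_1}^2]$. Lemmas~\ref{bud} and~\ref{mobilelsi} now give $\Ent(f^2)\preccurlyeq n^{5/4}\Dir(f)$. This is the proposition, provided $C_0$ is large enough.
\end{proof}

We can now prove Theorem~\ref{main}. Miclo's inequality \cite{Mic97} states that every probability density $u$ satisfies
\[\Ent(Pu)\leq\Ent(u)-\langle\sqrt u,(I-P^2)\sqrt u\rangle_\pi.\]
By Lemma~\ref{app} and Proposition~\ref{lsi}, there is $K\leq R^Cn^{9/4}$ such that
\[\Ent(Pu)\leq\Ent(u)-\frac1K\Big(\Ent(u)-e^R\,\E[u\mathbf 1_B]\Big).\]
Let $A$ be any set with $\pi(A)>e^{-R}$. Let $h_k$ be the mean, over $T\in A$, of the relative entropy of $P^k(T,\cdot)$ with respect to $\pi$. By stationarity, the mean of $P^k(T,B)$ over $T\in A$ is at most $\pi(B)/\pi(A)\leq e^{-3R}$. Therefore
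\[h_{k+1}\leq h_k-\frac{h_k-e^{-2R}}K.\]
Since $h_0=\log\#\T_n\leq Cn$, we get $h_k\leq2e^{-2R}$ for all $k\geq3RK$. By Pinsker's inequality, some $T\in A$ then satisfies $\|P^k(T,\cdot)-\pi\|_{TV}\leq e^{-R}$. So the exceptional set of the theorem cannot have measure larger than $e^{-R}$. \qed

\medskip
We close with the two places where our argument loses something.

\begin{rem}
The exponent $9/4$ is $1+1+1/4$. One factor $n$ is the number of edges. The rest is the cost of carrying about $n$ small objects along geodesics of length $n^{1/4}$ that merge on their way to $x$. We have no reason to think that these routes are optimal, and the gap with the lower bound of \cite{Bud17} is a factor $n$.
\end{rem}

The second loss is the defect in Proposition~\ref{lsi}. Our routes are expensive on maps with a large diameter or with large degrees, although we expect the walk to leave such maps quickly.

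\begin{conj}
From every starting point, the flip walk on $\T_n$ mixes in at most $n^{9/4+o(1)}$ steps.
\end{conj}

\appendix
\section{Moving the root, and periodicity}

A \emph{root move} replaces the root of a triangulation by a side of a triangle incident to it, with either orientation.

\begin{lem}\label{app}
Let $n$ be large. A root move can be realized by $O(1)$ flips at bounded dual distance from the root, so each transition of the walk is used by $O(1)$ root moves. Moreover, every $f$ satisfies $\Dir(f)\leq Cn\,\langle f,(I-P^2)f\rangle_\pi$.
\end{lem}

\begin{proof}
Call \emph{pentagon} a pair of edges whose duals form a path on three distinct vertices. Flipping these two edges alternately, five times in all, restores the triangulation and exchanges the two edges. This moves the root from one to the other. The root is flipped on the way, so we can choose its final orientation.

If two dual edges are parallel, a third edge at one of their ends forms a pentagon with each of them, and we move the root through it. To move the root between a dual loop and the edge that attaches it, we flip the latter. The two edges become parallel, we move the root, and we flip back. To reverse the root, we move it to a neighbouring edge and back. This proves the first statement.

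For the second, fix a transition that flips an edge $e$. A spanning tree of the dual shows that there are at least $cn$ pentagons whose triangles are incident neither to $e$ nor to the root. Choose one uniformly and perform its five flips, each preceded by the flip of $e$ or by its inverse. This realizes the given transition by five transitions of $P^2$, each of probability at least $cn^{-2}$. Each of those carries a total weight $O(1/n)$. Cauchy--Schwarz gives the claim.
\end{proof}

\end{document}
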